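\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Hau}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\Ex}{Ex}

\title[Boundary regularity in convex containers]{Boundary regularity of capillary minimizers in nonsmooth convex containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a convex container, with no smoothness assumption on its boundary. In $\R^3$, and for every adhesion coefficient in $(-1,1)$, we prove that the interface of an almost minimizer of the capillary energy is a bi-H\"older surface with boundary, provided no tangent cone of the container has an edge with exactly the critical Concus--Finn angle. For the relative perimeter in an arbitrary convex subset of $\R^{n+1}$, we prove the same regularity outside a set of dimension at most $n-3$. Examples show that tangent planes can be non-unique in $\R^3$, and that non-planar minimizing cones occur in $\R^4$.
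\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^{n+1}$, $n\ge2$, be an open container and let $\gamma\in(-1,1)$. The capillary energy of $E\subset\Omega$ in a Borel set $U$ is
\[
\F(E;U):=P(E;\Omega\cap U)+\gamma\,P(E;\de\Omega\cap U).
\]
We call $E$ an \emph{almost minimizer} in an open set $U$ if
\begin{equation}\label{eq:am}
\F(E;B_r(x))\le \F(F;B_r(x))+\omega(r)\,r^n
\end{equation}
whenever $F\subset\Omega$ and $E\Delta F\Subset B_r(x)\Subset U$, where $\omega(r)\to0$ as $r\to0$. It is a \emph{minimizer} if $\omega=0$. A drop of prescribed volume minimizing the energy, with or without gravity, is an almost minimizer. The question is what the interface $M:=\overline{\de^*E\cap\Omega}$ looks like near $\de\Omega$.

For smooth containers there is a well-developed answer. Taylor \cite{Tay} proved that $M$ is a smooth surface with boundary when $n=2$, and De Philippis and Maggi \cite{DPM} obtained partial regularity in all dimensions. The bound on the dimension of the singular set was lowered to $n-4$ in \cite{CEL} and to $n-5$ in \cite{WZ}. For $\gamma=0$ it is $n-7$, by Gr\"uter and Jost \cite{GJ,Gr}.

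For nonsmooth containers, the regularity theorems known to us concern wedges and polyhedra. Concus and Finn \cite{CF} found that the behavior of a capillary graph in a wedge of opening $\alpha$ changes when $\sin(\alpha/2)=|\gamma|$. Regularity at an edge was proved, in various settings, by Simon \cite{Sim}, Hildebrandt and Sauvigny \cite{HSa} and Li \cite{Li}. For $\gamma=0$, Edelen and Li \cite{EL} proved an Allard-type theorem in domains locally modelled on convex polyhedra. In the related setting of metric spaces without boundary and with lower Ricci bounds, Mondino and Semola \cite{MS} proved bi-H\"older regularity outside a set of ambient codimension three, which corresponds to dimension $n-2$ here.

General convex containers, whose edges and vertices may be dense in the boundary, were taken up for $\gamma=0$ by Leonardi and Vianello. They proved a monotonicity formula under a visibility condition \cite{LV2}, and showed that in $\R^3$ the interface skips the vertices of $\Omega$ \cite{LV1}. Following the stability analysis of \cite{LV3}, Vianello \cite{V} showed by a calibration that vertex-skipping fails for $n\ge4$. These works leave open the regularity of $M$ at the boundary points that it does reach. This is the problem we address.

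Write $A_{x,r}:=(A-x)/r$, and let $T_p\Omega:=\bigcup_{r>0}\Omega_{p,r}$ be the tangent cone of the convex set $\Omega$. A \emph{blow-up} of $E$ at $p$ is a limit of $E_{p,r_j}$ with $r_j\to0$. We say that $M$ is \emph{bi-H\"older regular} at $p\in M\cap\de\Omega$ if, for every $\sigma\in(0,1)$, there is a homeomorphism $g$ from a half-ball of $\R^n$ onto a neighborhood of $p$ in $M$ such that $g^{-1}(\de\Omega)$ is the flat face and
\[
C^{-1}|y-z|^{1/\sigma}\le|g(y)-g(z)|\le C|y-z|^\sigma .
\]
At interior points we use a ball instead.

An \emph{edge} of a convex cone $K\subset\R^3$ is a ray of $\de K$ along which the tangent cone of $K$ is a wedge of opening $\alpha<\pi$. It is \emph{critical} if $\sin(\alpha/2)=|\gamma|$. Our first result extends Taylor's theorem to convex containers.

\begin{theorem}\label{thm:3d}
Let $\Omega\subset\R^3$ be open and convex, $\gamma\in(-1,1)$, and let $E$ be an almost minimizer near $p\in M\cap\de\Omega$. Assume that $K:=T_p\Omega$ has no critical edge. Then $M$ is bi-H\"older regular at $p$.

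Moreover, every blow-up of $E$ at $p$ has the form $K\cap\{\nu\cdot x>0\}$ with $|\nu|=1$. The sector $K\cap\nu^\perp$ is bounded by two rays along which $\de K$ has tangent planes, whose inner normals satisfy Young's law $\nu\cdot\eta_1=\nu\cdot\eta_2=\gamma$. The cone $K$ coincides with $\{\eta_1\cdot x>0,\ \eta_2\cdot x>0\}$ on at least one side of $\nu^\perp$, and on both sides if $\gamma=0$.
\end{theorem}

The hypothesis is void if $\gamma=0$. In a convex polyhedron it excludes only finitely many values of $\gamma$. When it holds everywhere on the boundary of a bounded container, the interface of a minimizing drop is a compact surface with boundary. In particular it has finite topological type, and the contact line consists of finitely many disjoint Jordan curves.

Now let $\gamma=0$ and let $n$ be arbitrary. Denote by $\lin D$ the space of vectors $v$ with $D+\R v=D$. Following \cite{EL}, we call a pair $(D,E)$ \emph{horizontal} if $E=D\cap\{\nu\cdot x>0\}$ for a unit vector $\nu\in\lin D$. Let $\Sigma$ be the set of $p\in M$ at which no blow-up of $(\Omega,E)$ is horizontal.

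\begin{theorem}\label{thm:nd}
Let $\Omega\subset\R^{n+1}$ be any open convex set, $\gamma=0$, and let $E$ be an almost minimizer. At each $p\in M\setminus\Sigma$, all blow-ups are horizontal and $M$ is bi-H\"older regular. Moreover $\Sigma=\emptyset$ if $n=2$, and $\dim_{\Hau}\Sigma\le n-3$ if $n\ge3$.
\end{theorem}

In locally polyhedral domains, the bound $n-3$ follows from \cite{EL,LV1}, as noted in \cite{V}, and there the regular part is $C^{1,\beta}$. Our last result shows that in general convex containers one can have neither $C^1$ regularity nor a better bound on $\Sigma$. It also shows that vertices cannot be left out of Theorem \ref{thm:3d}.

\begin{theorem}\label{thm:ex}
\begin{itemize}
\item[(i)] For every $\gamma\in(-1,1)$ there are a convex $C^1$ domain $\Omega\subset\R^3$, a minimizer in $B_1$, and a point $p\in M\cap\de\Omega\cap B_1$, such that every line through the origin of $\de T_p\Omega$ is the contact line of some blow-up at $p$.
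\item[(ii)] For $\gamma=0$, some convex cone of $\R^4$ contains a minimizing cone whose interface lies in no hyperplane. The bound $n-3$ is attained for every $n\ge3$.
\item[(iii)] For every $\gamma\ne0$, some trihedral cone of $\R^3$ contains a minimizer whose interface passes through the vertex.
\end{itemize}
\end{theorem}

We make no claim at critical edges, or for $\gamma\neq0$ and $n\ge3$. The interface in (ii) is still a topological manifold with boundary, and we do not determine the first dimension in which this can fail.

Both regularity theorems reduce, through a boundary version of Reifenberg's theorem \cite{Rei}, to showing that all rescalings of $M$ at points near $p$ are almost planar. No monotonicity formula in $\Omega$ itself is used. In Theorem \ref{thm:3d}, the main point is to exclude cones made of several sectors touching at a vertex. We push such a cone off the vertex, in the spirit of Hardt and Simon \cite{HSi}. This creates a neck, which we show to be unstable by the harmonic function argument familiar from \cite{CSZ}. In Theorem \ref{thm:nd}, the tangent plane may rotate indefinitely, so the excess need not decay at a summable rate. We use decay only while the container gains no new direction of almost invariance, and argue by induction on the number of such directions.

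\subsection{Organization of the paper.}
Section \ref{sec:prel} collects preliminary facts, and Section \ref{sec:reif} contains the parametrization result. In Section \ref{sec:cones} we classify the minimizing cones in $\R^3$. Theorems \ref{thm:3d}, \ref{thm:nd} and \ref{thm:ex} are proved in Sections \ref{sec:3d}, \ref{sec:nd} and \ref{sec:ex}, respectively.

\section{Preliminary notions and basic notation}\label{sec:prel}

We refer to \cite{Giu,Mag} for sets of finite perimeter and interior regularity. Passing to $\Omega\setminus E$ changes the sign of $\gamma$, so \emph{we assume $0\le\gamma<1$ from now on}. Then
\[
\F(E;U)=(1-\gamma)P(E;\Omega\cap U)+\gamma P(E;U)
\]
is a positive measure in $U$. For open $U$ it is lower semicontinuous in $(\Omega,E)$, and $\F(E\cup F;U)+\F(E\cap F;U)\le\F(E;U)+\F(F;U)$. We write $\overline E$ for the support of $\chi_E$. Normals to interfaces point into $E$. A minimizer in $U=\R^{n+1}$ is called \emph{entire}.

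\subsection{Convex sets.}
Write $x=(x',t)\in\R^n\times\R$. Let $\mathcal C_L$ consist of $\R^{n+1}$ and of the sets $\{t>f(x')\}$ with $f:\R^n\to\R$ convex and $L$-Lipschitz. Our results are local, so we take all containers in $\mathcal C_L$ for a fixed $L$. Sets converge in $L^1_{\rm loc}$, and we fix a distance inducing this convergence.

A \emph{normal} of $\Omega$ at $y\in\de\Omega$ is a unit vector $\eta$ with $\eta\cdot(x-y)>0$ on $\Omega$. Limits of normals of $\Omega_j\to\Omega$ are normals of $\Omega$. The cone $\rec\Omega:=\lim_{R\to\infty}\Omega/R$ satisfies $\lin\rec\Omega=\lin\Omega$. For $x\in\overline\Omega$, the set $\Omega_{x,r}$ increases as $r$ decreases. Hence, if $\Omega_j\to\Omega$, $\overline{\Omega_j}\ni x_j\to q$ and $r_j\to0$, then
\begin{equation}\label{eq:contains}
\text{every limit of }(\Omega_j)_{x_j,r_j}\text{ contains }T_q\Omega .
\end{equation}

We call $q\in\overline\Omega$ \emph{coercive} if there is a vector $a$ with $|a|<1$ and $a\cdot\eta>\gamma$ for all normals $\eta$ at $q$; this is Emmer's condition \cite{Emm}. It holds at interior points, at points with a tangent plane, at wedge points with $\sin(\alpha/2)>\gamma$, and everywhere if $\gamma=0$.

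\subsection{Compactness.}
A sequence $(\Omega_j,E_j)$ is \emph{asymptotically minimizing} in $U$ if, on each compact subset of $U$, it satisfies \eqref{eq:am} with $\omega$ replaced by constants $\omega_j\to0$. Rescalings of an almost minimizer by radii $r_j\to0$, about points converging in $U$, have this property in $\R^{n+1}$.

\begin{lemma}\label{lem:cpt}
Let $(\Omega_j,E_j)$ be asymptotically minimizing in $U$, with $\Omega_j\to\Omega$. Along a subsequence $E_j\to E$, and the following hold in $U$.
\begin{itemize}
\item[(i)] $E$ is a minimizer and $\F(E_j;\cdot)\rightharpoonup\F(E;\cdot)$.
\item[(ii)] Limits of points of $\overline{E_j}$ belong to $\overline E$.
\item[(iii)] Near any coercive point of $\Omega$, the interfaces $M_j$ converge to $M$ in the Hausdorff sense, and $P(E_j;\Omega_j\cap B_r(x))\ge cr^n$ for $x\in M_j$, $r$ small and $j$ large.
\end{itemize}
\end{lemma}

\begin{proof}
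Comparison with $E_j\setminus B_r(x)$ gives energy bounds, and hence a limit $E$. Let $F\subset\Omega$ have locally finite perimeter, and work in a fixed ball. Choose $\delta_j\to0$ with $|f_j-f|\le\delta_j$ there, and put $F_j:=(F-\delta_je_t)\cap\Omega_j$. As functions of $x'$, the traces of $F_j$ and $F$ on the walls differ in $L^1$ by at most the local perimeter of $F$ in $\{f<t\le f+2\delta_j\}$, which tends to zero. Also $\nabla f_j\to\nabla f$ almost everywhere. So $\limsup\F(F_j;B)\le\F(F;\overline B)$ for balls $B$. Gluing $F_j$ to $E_j$ along a generic sphere, as in \cite[Theorem 21.14]{Mag}, gives (i).

Let $m(r):=|E_j\cap B_r(x)|$. The comparison with $E_j\setminus B_r(x)$ and the relative isoperimetric inequality give
\[
c\,m(r)^{n/(n+1)}\le m'(r)+\omega_jr^n\qquad\text{for a.e. }r .
\]
Thus, for a small $\eps=\eps(n,L)$ and $\omega_j\le\eps$, the bound $m(r)\le\eps r^{n+1}$ implies $m(r/2)\le\eps(r/2)^{n+1}$. It therefore fails at density points of $E_j$, which proves (ii).

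Near a coercive point, the divergence theorem for the constant field $a$ gives $\gamma P(G;\de\Omega_j)\le|a|P(G;\Omega_j)$ for all $G\subset\Omega_j$ in a small ball. So the same argument applies to $\Omega_j\setminus E_j$. The two volume estimates and the relative isoperimetric inequality in $\Omega_j\cap B_r(x)$ give (iii).
\end{proof}

If $\Omega_j\subset\Omega$, one can take $F_j=F\cap\Omega_j$ above. Consequently, minimizers among the sets that agree with $F\cap\Omega_j$ outside a ball subconverge to minimizers among the sets that agree with $F$ outside it. We refer to $F$ as the \emph{datum}.

\subsection{Monotonicity in cones.}
Let $\Omega$ be a cone with vertex $0$ and let $E$ be a minimizer. Radial vector fields preserve $\Omega$, so the varifold associated with $\F(E;\cdot)$ is stationary with respect to them. By the usual computation, $r^{-n}\F(E;B_r)$ is nondecreasing, and it is constant on $(0,R)$ only if $E$ is a cone in $B_R$. In particular, blow-ups at $0$ are cones, and so are blow-downs of entire minimizers.

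We also use two standard facts. A blow-up of a minimizing cone at $q\neq0$ is invariant along $q$. If a minimizer and its container are invariant along a subspace, the cross-section is a minimizer.

\section{Parametrization up to the boundary}\label{sec:reif}

\begin{proposition}\label{prop:reif}
Let $p\in M$ and $c>0$. Assume that, whenever $M\ni x_j\to p$ and $r_j\to0$, along a subsequence
\[
\Omega_{x_j,r_j}\to D,\qquad E_{x_j,r_j}\to D\cap\{\nu\cdot x>0\},\qquad M_{x_j,r_j}\to\overline D\cap\nu^\perp,
\]
the last in the local Hausdorff sense. Assume also that some unit vector $w\perp\nu$ satisfies $w\cdot\eta\ge2c$ for all normals $\eta$ of $D$. Then $M$ is bi-H\"older regular at $p$.
\end{proposition}

\begin{proof}
For $p\in\Omega$ this is Reifenberg's theorem, so let $p=0\in\de\Omega$. We fix $\vartheta$ small, then $\eps$ much smaller, and set $r_j:=\vartheta^j$. The constants $C,C_0,c_0$ depend only on $n,L,c$.

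After a dilation, for each $x\in M\cap B_{10}$ and $r\le1$ there are unit vectors $\nu=\nu_{x,r}$ and $w\perp\nu$ with the following properties in $B_{r/\eps}(x)$:
\begin{itemize}
\item $M$ and $\overline\Omega\cap(x+\nu^\perp)$ lie within $\eps r$ of each other;
\item $E$ agrees with $\Omega\cap\{\ell_{x,r}>0\}$ outside $\{|\ell_{x,r}|\le\eps r\}$, where $\ell_{x,r}(y):=\nu\cdot(y-x)$;
\item $w\cdot\eta\ge c$ for all normals $\eta$ of $\Omega$.
\end{itemize}
Since $B_{cr}(x+rw)\subset\Omega$, these properties determine $\nu$ up to $C\eps$. For the same reason, $\nu_{x,r}$ changes by at most $C\eps$ when $x$ moves by $10r$, and by at most $C\eps/\vartheta$ when $r$ is replaced by $\vartheta r$.

\smallskip\noindent\textbf{Step 1: approximating surfaces.}
Take a maximal $r_j$-separated set $\{x_i\}\subset M\cap B_{10}$. Take a smooth partition of unity $\{\chi_i\}$ on $\bigcup B_{2r_j}(x_i)$, with $\chi_i$ supported in $B_{3r_j}(x_i)$ and $|\nabla\chi_i|\le C/r_j$. The function $u_j:=\sum\chi_i\ell_{x_i,r_j}$ satisfies
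\[
|u_j-\ell_{x,r_j}|+r_j|\nabla u_j-\nu_{x,r_j}|\le C\eps r_j\quad\text{in }B_{r_j}(x),\qquad x\in M\cap B_{10}.
\]
Let $S_j:=\{y\in\overline\Omega\cap B_1:\dist(y,M)<r_j,\ u_j(y)=0\}$. Moving by $C\eps r_j$ along $w$ and $\nu$ takes a point of $S_j$ into $\overline\Omega\cap(x+\nu^\perp)$. So $S_j$ lies within $C\eps r_j$ of $M$.

\smallskip\noindent\textbf{Step 2: a transversal field tangent to the wall.}
We use the bi-Lipschitz coordinates $(x',t-f(x'))$, in which $\Omega$ is a half-space. In these coordinates the gradient of $\ell_{x_i,r_j}$ is $(\nu'+\nu_th,\nu_t)$, where $\nu=(\nu',\nu_t)$ and $h$ is a subgradient of $f$. For $|h|\le L$ these vectors form a convex set at distance at least $c_0>0$ from the origin. Hence some unit vector $\xi_i$ has scalar product at least $c_0$ with all of them.

If $B_{3r_j}(x_i)$ meets the wall, we choose $\xi_i$ parallel to the wall, as follows. Every $h$ in the convex hull of the subgradients relevant to this ball satisfies $w_t-w'\cdot h\ge c$. From
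\[
0=w\cdot\nu=w'\cdot(\nu'+\nu_th)+\nu_t(w_t-w'\cdot h)
\]
we get $c|\nu_t|\le|\nu'+\nu_th|$. Thus $|\nu'+\nu_th|\ge c_0$ after decreasing $c_0$, and we separate this convex set from the origin in $\R^n$.

The field $\xi:=\sum\chi_i\xi_i$ is $C/r_j$-Lipschitz, and its flow preserves the wall. Within distance $r_{j+1}$ of $M\cap B_{10}$, both $u_j$ and $u_{j+1}$ increase along the flow at rate at least $c_0/2$.

\smallskip\noindent\textbf{Step 3: the limit map.}
Following the flow for a time at most $C\eps r_j$ defines a map $\pi_j:S_j\cap B_{3/4}\to S_{j+1}$. It is $C_0$-Lipschitz. For pairs of points closer than $\sqrt\eps\,r_j$, this follows from the Lipschitz bound on $u_{j+1}$ and its rate of increase. For the other pairs, it follows from $|\pi_j(y)-y|\le C\eps r_j$. The inverse is obtained in the same way, so $\pi_j$ is $C_0$-bi-Lipschitz and its image contains $S_{j+1}\cap B_{1/2}$.

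The maps $\pi_{j-1}\circ\dots\circ\pi_0$ converge on $S_0\cap\overline B_{1/2}$, with error at most $r_j/4$, to a map $g$ with values in $M$. For every $j$,
\[
C_0^{-j}|y-z|-\tfrac12\vartheta^j\le|g(y)-g(z)|\le C_0^j|y-z|+\tfrac12\vartheta^j .
\]
Optimizing in $j$ gives lower and upper H\"older bounds with exponents $\log\vartheta/\log(C_0\vartheta)$ and $\log\vartheta/\log(\vartheta/C_0)$. Both tend to $1$ as $\vartheta\to0$.

The flow takes each point of $M\cap B_{1/4}$ to $S_j$ within time $C\eps r_j$, and takes points of the wall to $S_j\cap\de\Omega$. By compactness, the image of $g$ contains $M\cap B_{1/4}$, and the image of $S_0\cap\de\Omega$ contains $M\cap\de\Omega\cap B_{1/4}$. Also $g$ is injective and maps the wall into itself. Finally, by Step 2, near the wall $S_0$ is a Lipschitz graph over a half-hyperplane in the flattened coordinates.
\end{proof}

\section{Minimizing cones in dimension three}\label{sec:cones}

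In this section $K\subsetneq\R^3$ is an open convex cone. The main result is the following.

\begin{theorem}\label{thm:cones}
Assume that $K$ has no critical edge, and let $E\subset K$ be a nonempty minimizing cone. Then every point of $\overline K\setminus\{0\}$ is coercive. Either $E=K$, or $E$ has the form described in Theorem \ref{thm:3d} and $\F(E;B_1)>\F(K;B_1)$. For fixed $K$, the energy $\F(E;B_1)$ can take only countably many values.
\end{theorem}

By interior regularity, the link of $\de E\cap K$ is a union of disjoint geodesics. So $\de E\cap K$ is a disjoint union of \emph{sectors} $K\cap\nu^\perp$, locally finite in $K$.

\begin{lemma}\label{lem:ray}
Let $E$ be a minimizing cone and $q\in\de K\setminus\{0\}$. If $q$ is in the closure of a sector with normal $\nu$, then this sector is unique, $K$ has a unique normal $\eta$ at $q$, and $\nu\cdot\eta=\gamma$. If $q\in\overline E$ lies on an edge of opening $\alpha$, then $\sin(\alpha/2)\ge\gamma$.
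\end{lemma}

\begin{proof}
Blow up at $q$, blow up again at the origin, and take a cross-section. We get a nonempty minimizing cone in a planar angle of opening $\alpha\le\pi$. Its interface contains one ray for each sector through $q$. It has at most one ray, since the corner between two consecutive rays could be cut off.

Suppose that there is a ray, at angle $\psi$ from the wet side. Sliding its endpoint along the two sides gives $\cos\psi\le-\gamma$ and $\cos(\alpha-\psi)\le\gamma$. This forces $\alpha=\pi$ and $\cos\psi=-\gamma$, that is, $\nu\cdot\eta=\gamma$. If there is no ray, the cone fills the angle, and removing an isosceles triangle gives $\sin(\alpha/2)\ge\gamma$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $D$ be $\R^3$ or a half-space with normal $\eta$. An entire minimizer in $D$ with nonempty interface has the form $D\cap\{\nu\cdot x>b\}$, with $\nu\cdot\eta=\gamma$ in the second case.
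\end{lemma}

\begin{proof}
The case of $\R^3$ is classical. In a half-space, two disjoint sectors would have the same boundary line. By Lemma \ref{lem:ray}, the claim thus holds for cones, and these all have energy $(1+\gamma)\pi/2$ in $B_1$.

In general, a blow-down is such a cone by Lemma \ref{lem:cpt}(iii). Hence the wall has a point near which $E$ fills $D$, and a point near which $E$ is empty. So $M$ meets the wall. At a contact point, the monotone energy ratio has the same limit at $0$ and at $\infty$, and therefore $E$ is a cone.
\end{proof}

From now on $K$ is not a half-space. Then each sector $S$ has opening $\beta<\pi$: otherwise $K$ would be invariant along a boundary ray $\R_+q$ of $S$, and $K=T_qK$ would be a half-space. Let $\nu$ be the normal of $S$, and let $\eta_1,\eta_2$ be the normals of $K$ along its two rays. These three vectors are linearly independent. Set
\[
W:=\{\eta_1\cdot x>0,\ \eta_2\cdot x>0\}\supset K,\qquad T:=W\cap\{\nu\cdot x<0\},
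\]
and note that $W\cap\nu^\perp=S$.

The link of $T$ is an isosceles spherical triangle with base $\beta$ and base angles $\arccos\gamma$. Let $b$ be the length of its equal sides and $\alpha$ the opening of $W$. Napier's rules give
\begin{equation}\label{eq:nap}
\cos\tfrac\alpha2=\sqrt{1-\gamma^2}\,\cos\tfrac\beta2,\qquad \tan\tfrac\beta2\,\cot b=\gamma .
\end{equation}
Hence $\sin(\alpha/2)>\gamma$. By the concavity of $\arctan$, also $\beta>2\gamma b$.

\begin{lemma}\label{lem:tri}
A nonempty minimizing cone $E$ has finitely many sectors $S_1,\dots,S_m$. The associated trihedra $T_1,\dots,T_m$ are the components of $K\setminus\overline E$. In particular,
\begin{equation}\label{eq:dens}
\F(E;B_1)=\F(K;B_1)+\sum_{i=1}^m\Big(\frac{\beta_i}2-\gamma b_i\Big),
\end{equation}
where each summand is positive.
\end{lemma}

\begin{proof}
We first show that $T\subset K$. Let $\eta$ be a normal at a point $x\in\de K$ with $\nu\cdot x<0$. Since $\eta$ is nonnegative on $W\cap\nu^\perp$, we can write $\eta=a_1\eta_1+a_2\eta_2+a_3\nu$ with $a_1,a_2\ge0$. From $\eta\cdot x=0$ we get $a_3\ge0$, with $a_3>0$ if $x\in W$. As $a_1+a_2+a_3\ge1$,
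\begin{equation}\label{eq:sign}
\nu\cdot\eta\ge\gamma+(1-\gamma)a_3 .
\end{equation}

Let $\varphi\ge0$ be Lipschitz with compact support on $\nu^\perp$, and extend it to be constant along $\nu$. Compare $E$ with $E\cup G$, where $G:=K\cap\{-\varphi<\nu\cdot x<0\}$. The interface loses the base of $G$ and gains at most its top, while the wet region gains at most $\de G\cap\de K$. The divergence theorem for the field $\nu$ on $G$ then gives
\[
\int_{\de^* G\cap\de K}(\nu\cdot\eta-\gamma)\,d\Hau^2\le\frac12\int_{\nu^\perp}|\nabla\varphi|^2 .
\]
For logarithmic cutoffs $\varphi\uparrow1$, the right side tends to zero. By \eqref{eq:sign} and homogeneity, $\de K\cap T=\emptyset$. Since $T$ is connected and meets $K$, we obtain $T\subset K$.

Another sector meeting $T$ would lie in $T$, with one ray on each lateral face. Its normal $\nu'\neq\nu$ would satisfy $\nu'\cdot\eta_i=\gamma$, so $\nu+\nu'$ would be a nonnegative multiple of $\eta_1+\eta_2$. Then $\nu\cdot x\ge0$ on that sector, which is absurd. So $T$ is a component of $K\setminus\overline E$. Every component is adjacent to a sector, and thus has this form.

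Finally, $\sum\beta_i<\infty$. If there were infinitely many sectors, \eqref{eq:nap} would give infinitely many edges with openings tending to $2\arcsin\gamma<\pi$. This is impossible for a convex cone.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:cones}).]
Lemma \ref{lem:half} covers the half-space. Otherwise, each edge of $K$ lies in $\overline E$ or is the edge of some $T_i$. By Lemma \ref{lem:ray}, \eqref{eq:nap} and the hypothesis, it satisfies $\sin(\alpha/2)>\gamma$. This proves coercivity. Since $K$ has countably many edges, the claims on the energy follow from \eqref{eq:nap} and \eqref{eq:dens}.

It remains to show that $m\le1$. If $\gamma=0$ and $m\ge1$, Lemma \ref{lem:tri} applies to $K\setminus E$ too, and gives $K=W$ and $m=1$. So let $\gamma>0$, and suppose that $m\ge2$.

\smallskip\noindent\textbf{Step 1: $E$ is the only minimizer with datum $E$ outside $B_1$.}
Any such minimizer $F$ is entire. By analytic continuation its interface contains all the $S_i$, and so does the interface of a blow-up of $F$ at $0$. By \eqref{eq:dens}, the energy ratio of $F$ at $0$ is at least $\F(E;B_1)$, which is its ratio at infinity. So $F$ is a cone, and $F=E$.

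\smallskip\noindent\textbf{Step 2: opening a neck.}
Let $\nu$ be the normal of $S_1$, and put $E^s:=E\cap\{\nu\cdot x>s|x|\}$. We claim that
\begin{equation}\label{eq:drop}
\F(E^s;B_1)<\F(E;B_1)\qquad\text{for small }s>0 .
\end{equation}
Let $q$ be an endpoint of the arc $S_1\cap\de B_1$, with normal $\eta_1$. Write $\nu=\gamma\eta_1+\sqrt{1-\gamma^2}\,\tau$, where $(q,\tau,\eta_1)$ is orthonormal. Let $x\in\de K$ be close to $q$, with $\nu\cdot x>0$ and normal $\eta$. Then $x\cdot\tau>0$, while $x\cdot q$, $x\cdot\eta_1$, $\eta\cdot q$ and $\eta\cdot\eta_1$ are nonnegative. So $\eta\cdot x=0$ implies $\eta\cdot\tau\le0$, and hence $\nu\cdot\eta\le\gamma$.

On the unit sphere put $h:=\nu\cdot x$ and $G_s:=K\cap\{0<h<s\}$. The divergence theorem for $\nabla h/|\nabla h|$ on $G_s$ shows that $2\F(E^s;B_1)-2\F(E;B_1)$ equals
\[
-\int_{G_s}\frac h{\sqrt{1-h^2}}+\int_{\de G_s\cap\de K}\Big(\frac{\nu\cdot\eta}{\sqrt{1-h^2}}-\gamma\Big)\le-cs^2+Cs^3 .
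\]
This proves \eqref{eq:drop}.

Let $F^s$ be any minimizer with datum $E^s$ outside $B_1$. By submodularity, $F^s\cup E$ is a minimizer with datum $E$. So $F^s\subset E$ by Step 1. If $0\in\overline{F^s}$, a blow-up of $F^s$ at $0$ is a nonempty minimizing cone contained in $E$. A trihedron is determined by its edge, so this cone has $T_1,\dots,T_m$ among its trihedra. Monotonicity and \eqref{eq:dens} then give $\F(E;B_1)\le\F(F^s;B_1)\le\F(E^s;B_1)$, against \eqref{eq:drop}. Therefore $0\notin\overline{F^s}$. Also, $F^s\to E$ as $s\to0$, by lower semicontinuity and Step 1.

Fix $y_i\in T_i\cap B_{1/8}$ for $i=1,2$. These points are joined by a path in $(K\cap B_{1/8})\setminus\overline{F^s}$ passing close to the vertex. Now approximate $K$ from inside by smooth convex sets, and minimize in these with datum $E^s$. A diagonal argument gives smooth convex sets $K_j\to K$ and minimizers $F_j\to E$ in $B_1$, such that $y_1$ and $y_2$ are joined in $(K_j\cap B_{1/8})\setminus\overline{F_j}$.

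The interfaces $M_j$ are smooth up to the wall \cite{Tay,DPM}, and converge smoothly to $\bigcup S_i$ inside $K$. Close the path by a fixed arc in $K\cap B_{1/8}$ that runs through the convex set $E$ and crosses $S_2$ and $S_1$ once, transversally. The resulting loop crosses $M_j$ exactly twice. Each component of $M_j\cap K_j\cap B_{1/4}$ separates the convex set $K_j\cap B_{1/4}$. Hence \emph{the sheets over $S_1$ and $S_2$ are connected within $M_j\cap B_{1/4}$}.

\smallskip\noindent\textbf{Step 3: intrinsic convergence up to the wall.}
Let $q\in B_1\setminus\{0\}$ lie on a ray of $S_i$, with normal $\eta$, and let $M_j\cap K_j\ni x_j\to q$. Rescale at $x_j$ by $\dist(x_j,\de K_j)$. By \eqref{eq:contains}, Lemma \ref{lem:half} and interior regularity, the normal of $M_j$ satisfies $\nu_j(x_j)\cdot\eta\to\gamma$.

So the function $z:=\eta\cdot x/\sqrt{1-\gamma^2}$, which is harmonic on $M_j$, satisfies $|\nabla z|\to1$ uniformly near compact pieces of the ray. There, along $\de M_j$, the angle between $\nabla z$ and the inner conormal tends to zero, because the normals of $K_j$ tend to $\eta$. Fix a small $\tau>0$. Each gradient line of $z$ near the ray thus runs from the wall to the curve $\{z=\tau\}$, near which the convergence is smooth.

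The harmonic conjugate $z^*$ labels these lines. So $(z^*,z)$ is a conformal chart, with conformal factor tending to $1$, onto a region $\{g_j(z^*)\le z\le\tau\}$ with $g_j\to0$ in $C^1$. We straighten $g_j$, patch these charts with the interior graphs, and diagonalize. We obtain $\delta_j\to0$ and embeddings
\[
\Psi^i_j:\overline{S_i}\cap\{\delta_j\le|x|\le\tfrac12\}\to M_j
\]
that send the straight sides to the wall. They satisfy $|\Psi_j^i(x)-x|\le o(1)|x|$, their pull-back metrics tend uniformly to the flat one, and their images cover $M_j\cap\{2\delta_j\le|x|\le\frac13\}$.

\smallskip\noindent\textbf{Step 4: the neck is unstable.}
Let $N_j$ be the union of $M_j\cap B_{1/4}$ and of these images. Let $A_j$ be the union of the images of $\{\frac18\le|x|\le\frac12\}$. Let $u_j$ be harmonic on $N_j$, with Neumann condition on the wall, equal to $0$ on the outer arc of the first sheet and to a positive constant on the other outer arcs. By Step 2 and unique continuation, we can choose the constant so that
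\begin{equation}\label{eq:norm}
\int_{A_j}w_j^2=1,\qquad w_j:=|\nabla u_j| .
\end{equation}

Let $\kappa\le0$ be the Gauss curvature of $M_j$, $k_g$ the geodesic curvature of its boundary, $\mu$ its outer conormal, and $H\ge0$ the mean curvature of $\de K_j$. The stability inequality (see \cite{RS} and \cite[(3.8)]{Li}) reads
\[
\int_{M_j}\big(|\nabla\varphi|^2+2\kappa\varphi^2\big)+\int_{\de M_j}k_g\varphi^2\ge\int_{\de M_j}\frac{H\varphi^2}{\sqrt{1-\gamma^2}}\ge0 .
\]
We have $\frac12\Delta w_j^2=2|\nabla w_j|^2+\kappa w_j^2$ almost everywhere, and $\frac12\de_\mu w_j^2=-k_gw_j^2$ on the wall. Take $\varphi=\zeta w_j$, with $\zeta\in C^\infty_c(B_{1/4})$ equal to $1$ on $B_{1/5}$. After integration by parts the boundary terms cancel, and
\[
\int\zeta^2|\nabla w_j|^2\le\int w_j^2|\nabla\zeta|^2+\int\kappa\zeta^2w_j^2\le C .
\]
Integrating along the radii of the sectors and using \eqref{eq:norm}, we find that $w_j\circ\Psi_j^i$ is bounded in $L^2$ on its whole domain, uniformly in $j$.

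Subtract from $u_j\circ\Psi^i_j$ its value on the outer arc. These functions subconverge, weakly in $H^1$ away from $0$, to a harmonic function of finite energy on $S_i\cap B_{1/2}$. The limit has Neumann condition on the sides and vanishes on the arc, so it is zero. Rellich's theorem and Caccioppoli's inequality now give $\int_{A_j}w_j^2\to0$, contradicting \eqref{eq:norm}.
\end{proof}

\section{Regularity in dimension three}\label{sec:3d}

\begin{proof}[Proof (of Theorem \ref{thm:3d}).]
Let $p=0$. The function
\[
\Theta(E,r):=r^{-2}\int(1-|x|/r)_+\,d\F(E;\cdot)
\]
is bounded and continuous in $r$, and it passes to the limit under blow-up. Every blow-up $E'$ is a nonempty entire minimizer in $K$. So $\Theta(E',\cdot)$ is nondecreasing, and it is constant on $(0,R)$ only if $E'$ is a cone in $B_R$.

\smallskip\noindent\textbf{Step 1: $\Theta(E,r)$ has a limit as $r\to0$.}
Otherwise, by Theorem \ref{thm:cones}, we can pick $\lambda$ strictly between the lower and upper limits that is not the value of $\Theta$ on any minimizing cone in $K$. There are $\delta>0$ and radii $s_j<t_j\to0$ such that $\Theta(E,s_j)>\lambda+\delta$ and $t_j$ is the first radius after $s_j$ at which $\Theta=\lambda$.

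The monotonicity for blow-ups forces $t_j/s_j\to\infty$. A blow-up $E'$ along $t_j$ then has $\Theta\ge\lambda$ on $(0,1)$ and $\Theta(E',1)=\lambda$. So $\Theta(E',\cdot)=\lambda$ on $(0,1)$, and the blow-up of $E'$ at $0$ contradicts the choice of $\lambda$.

\smallskip\noindent\textbf{Step 2: blow-ups at $p$.}
By Step 1, all blow-ups are cones with the same energy. Suppose that one equals $K$. Then all do, by Theorem \ref{thm:cones}. By Lemma \ref{lem:cpt}(iii), $M\cap\de B_r=\emptyset$ for all small $r$, which contradicts $0\in M$. So all blow-ups have the stated form, and the rescaled interfaces converge to the closed sectors in the Hausdorff sense.

The set of blow-ups is compact. Hence there is $c>0$ such that each of these sectors contains a unit vector $w$ with $B_{2c}(w)\subset K$. We may assume $2c\le\sqrt{1-\gamma^2}$.

\smallskip\noindent\textbf{Step 3: moving centers.}
Let $M\ni x_j\to0$ and $r_j\to0$, and pass to subsequences. If $|x_j|/r_j$ is bounded, the rescalings at $(x_j,r_j)$ converge to a translate of a blow-up at $0$.

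Otherwise $x_j/|x_j|$ tends to a point $q\ne0$ in one of the closed sectors, so $T_qK$ is a half-space or $\R^3$. By \eqref{eq:contains}, applied to $\Omega/|x_j|$, the same is true of the limit of $\Omega_{x_j,r_j}$. Then Lemmas \ref{lem:cpt} and \ref{lem:half} apply.

In both cases the hypotheses of Proposition \ref{prop:reif} hold, and the proof is complete.
\end{proof}

\section{Partial regularity in every dimension}\label{sec:nd}

Throughout this section $\gamma=0$. The key result says that horizontality propagates to all smaller scales.

\begin{theorem}\label{thm:prop}
Let $(\Omega_j,E_j)$ be asymptotically minimizing in $\R^{n+1}$, with $0\in M_j$, and assume that it converges to a horizontal pair. If $0<r_j\le1$, then every limit of $(\Omega_j/r_j,E_j/r_j)$ is horizontal.
\end{theorem}

We begin with a linear fact and a rigidity lemma.

\begin{lemma}\label{lem:lin}
Let $v\in H^1_{\rm loc}(\overline{K})$ be harmonic in an open convex cone $K\subset\R^n$, with Neumann condition. If $v$ is homogeneous of degree in $(0,1]$, then $v(x)=\xi\cdot x$ with $\xi\in\lin K$.
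\end{lemma}

\begin{proof}
Consider the link of a convex cone in $\R^d$, $d\ge2$. Its first nonzero Neumann eigenvalue is at least $d-1$, and equality forces the diameter to be $\pi$. This is elementary for $d=2$. For $d\ge3$ it is the Lichnerowicz--Obata theorem for $\mathrm{RCD}^*(d-2,d-1)$ spaces \cite{Ket}.

So we may assume that $v$ has degree $1$. Its derivatives along $\lin K$ are Neumann harmonic of degree $0$, hence constant. After subtracting a linear function, $v$ is a function on $K\cap(\lin K)^\perp$, a cone that contains no line. This cone is trivial, or a half-line, or has a link of diameter less than $\pi$. In each case $v=0$.
\end{proof}

Fix a subspace $V\ne\{0\}$. For $0\in M$, define
\[
\fl(E,r):=\inf_\nu\sup_{M\cap B_r}\frac{|\nu\cdot x|}r,\qquad
\Ex(E,r):=\inf_{\nu,b}\,r^{-n-2}\int_{M\cap B_r}(\nu\cdot x-b)^2\,d\Hau^n,
\]
where $\nu$ ranges over the unit vectors of $V$ and $b\in\R$.

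\begin{lemma}\label{lem:rig}
Let $\mathcal K\subset\mathcal C_L$ be a compact family of cones $K$ with $\lin K=V$. There is $\eps_0>0$ with the following property. If $E$ is an entire minimizer in $D\in\mathcal C_L$, with $\rec D\in\mathcal K$, $0\in M$ and $\fl(E,R)\le\eps_0$ for all large $R$, then $(D,E)$ is horizontal.
\end{lemma}

\begin{proof}
We claim that each $K\in\mathcal K$ admits $\vartheta\in(0,\frac12)$ and $\delta>0$ such that
\begin{equation}\label{eq:decay}
\Ex(E,\vartheta)\le\tfrac12\Ex(E,1)
\end{equation}
for every entire minimizer with $0\in M$ and $\Ex(E,1)\le\delta$, in a $V$-invariant container $\delta$-close to $K$.

This implies the lemma. Indeed, cover $\mathcal K$ by finitely many of these $\delta$-neighborhoods. Then $D/R$ lies in a fixed one for all large $R$, and $\Ex(E,R)\le C\eps_0^2\le\delta$. So $\Ex(E,R)\le2^{-k}\Ex(E,\vartheta^{-k}R)\to0$ as $k\to\infty$. Thus $M$ lies in a hyperplane with normal in $V$, and the pair is horizontal.

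Suppose that the claim fails for a $\vartheta$ to be fixed below. We get $D_j\to K$ and minimizers $E_j$ violating \eqref{eq:decay}, with $0<\eps_j^2:=\Ex(E_j,1)\to0$. After rotations in $V$, the excess is attained by $h_j=\nu\cdot x-b_j$ with $\nu$ fixed. By Lemma \ref{lem:cpt}, $\sup_{M_j\cap B_{3/4}}|h_j|\to0$, and in $B_1$ the limit interface is $K':=K\cap\nu^\perp$.

Fields of the form $\varphi\nu$ preserve $D_j$. With $\nabla$ the gradient on $M_j$, we therefore have
\begin{equation}\label{eq:harm}
\int_{M_j}\nabla h_j\cdot\nabla\varphi=0\quad\text{for all }\varphi\in C_c^\infty(\R^{n+1}),\qquad\int_{M_j\cap B_{3/4}}|\nabla h_j|^2\le C\eps_j^2 .
\end{equation}
The second formula follows from the first with $\varphi=\zeta^2h_j$.

By interior regularity, $M_j$ is a minimal graph over compact subsets of $K'\cap B_1$. Hence $h_j/\eps_j$ subconverges smoothly there to a harmonic function $v\in H^1(K'\cap B_{3/4})$ with $\|v\|_{L^2}\le1$. By Lemma \ref{lem:cpt}(i), the area of $M_j$ does not concentrate at the wall. So \eqref{eq:harm} passes to the limit, and $v$ satisfies the Neumann condition.

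Expand $v$ in homogeneous solutions. By Lemma \ref{lem:lin}, there is $\ell(x)=a+\xi\cdot x$, with $\xi\in V\cap\nu^\perp$, such that
\begin{equation}\label{eq:lindecay}
\int_{K'\cap B_\vartheta}(v-\ell)^2\le C\vartheta^{n+2+\varsigma}\le\tfrac14\vartheta^{n+2}.
\end{equation}
Here $C$ and $\varsigma>0$ depend only on $K$, and the last inequality fixes $\vartheta$.

Next we show that $h_j^2/\eps_j^2$ does not concentrate at the wall, if there is one. Let $s:=t-f_j(x')$ and $w:=e_t-(e_t\cdot\nu)\nu$. Then $\de_ws=1$, because $s$ is invariant along $\nu$. Since $w\perp\nu$, the component of $w$ normal to $M_j$ is at most $|\nabla h_j|$. Hence $w\cdot\nabla s\ge1-C|\nabla h_j|$.

Take a cutoff $\zeta\in C^\infty_c(B_{3/4})$ equal to $1$ on $B_{1/2}$, and test interior stationarity with the field $\min\{s,\tau\}\zeta h_j^2w$. This is justified by first mollifying $s$ and replacing $\min\{\cdot,\tau\}$ by smooth nondecreasing functions that vanish near $0$ and have slope at most $1$. Using \eqref{eq:harm}, we obtain
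\[
\int_{M_j\cap\{s<\tau\}}\zeta h_j^2\le C\tau\eps_j^2+C\int_{M_j}\zeta h_j^2|\nabla h_j|\le C\Big(\tau+\sup_{M_j\cap B_{3/4}}|h_j|\Big)\eps_j^2 .
\]
Therefore $\eps_j^{-2}\int_{M_j\cap B_\vartheta}(h_j-\eps_j\ell)^2$ converges to the left side of \eqref{eq:lindecay}. The Euclidean gradient of $h_j-\eps_j\ell$ lies in $V$ and has length at least $1$. So \eqref{eq:decay} holds for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:prop}).]
Let $(D,E)$ be the horizontal limit and $V:=\lin D$. Let $(D_\infty,E_\infty)$ be a limit at the scales $r_j$; we may assume that $r_j\to0$. Call \emph{intermediate} any subsequential limit $(D',E')$ at scales $\rho_j\in[r_j,1]$. The intermediate pairs form a compact set, and satisfy $D\subset D'\subset D_\infty$. We argue by downward induction on $k:=\dim V$. For $k=n+1$, only the first case below occurs.

\smallskip\noindent\textbf{Case 1: $\lin D_\infty=V$.}
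Let $\eps_0$ be given by Lemma \ref{lem:rig} for the family of cones between $\rec D$ and $\rec D_\infty$. If $(D_\infty,E_\infty)$ is not horizontal, then $\fl(E_\infty,R)>\eps$ for some $R\ge1$ and some $\eps\in(0,\eps_0)$. Let
\[
\rho_j:=\sup\{\rho\le1:\fl(E_j,\rho)>\eps\}.
\]
Then $\rho_j\ge Rr_j$ for large $j$, and $\rho_j\to0$ because $(D,E)$ is horizontal. An intermediate pair along $\rho_j$ has $\fl(E',R')\le\eps$ for all $R'>1$, and $\fl(E',2)\ge\eps/2$. This contradicts Lemma \ref{lem:rig}.

\smallskip\noindent\textbf{Case 2: $\lin D_\infty\supsetneq V$.}
Let $\mathcal D$ be the compact set of containers $D'\in\mathcal C_L$ with $0\in\overline{D'}$ and $\dim\lin D'>k$. The distance from $\Omega_j/\rho$ to $\mathcal D$ is continuous in $\rho$. As $j\to\infty$, it tends to a positive number for $\rho=1$ and to zero for $\rho=r_j$.

So, for each small $a>0$, there is an intermediate pair whose container has distance $a$ from $\mathcal D$. This pair has $\lin D'=V$, and is horizontal by Case 1 applied to its own scales. Letting $a\to0$, we obtain a horizontal intermediate pair with container in $\mathcal D$, at some scales $\rho_j$. We conclude by the inductive hypothesis, applied to $(\Omega_j/\rho_j,E_j/\rho_j)$ with the radii $r_j/\rho_j$.
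\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:nd}).]
Let $p$ have a horizontal blow-up along $\rho_i\to0$, and let $M\ni x_j\to p$ and $r_j\to0$. Choose $i(j)\to\infty$ so slowly that $|x_j-p|+r_j=o(\rho_{i(j)})$. The rescalings at $(x_j,\rho_{i(j)})$ tend to the same horizontal pair. By Theorem \ref{thm:prop}, all limits of the rescalings at $(x_j,r_j)$ are horizontal. Their containers have normals $\eta\perp\nu$ with $e_t\cdot\eta\ge(1+L^2)^{-1/2}$. So Proposition \ref{prop:reif} applies, with $w$ parallel to $e_t-(e_t\cdot\nu)\nu$ whenever there is a wall.

For $n=2$, Theorem \ref{thm:3d} and Lemma \ref{lem:half} give $\Sigma=\emptyset$. For $n\ge3$ we adapt Federer's dimension reduction. Write $\Sigma=\bigcup_{\eps>0}\Sigma_\eps$, where $x\in\Sigma_\eps$ means that $(\Omega_{x,r},E_{x,r})$ has distance greater than $\eps$ from all horizontal pairs for all small $r$.

Suppose that $(\Omega_j,E_j)\to(D,E')$ is asymptotically minimizing and that $\Sigma_\eps(E_j)\ni x_j\to x$. Then $x\in\Sigma(E')$. Otherwise, by a diagonal argument, suitable rescalings at $x_j$ would tend to a horizontal pair, and Theorem \ref{thm:prop} would contradict $x_j\in\Sigma_\eps(E_j)$. By the density theorem for $\Hau^s_\infty$ (see \cite[Chapter 11]{Giu}), we deduce:
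\begin{itemize}
\item[$(*)$] if $A\subset\Sigma$ and $\Hau^s(A)>0$, then some blow-up $E'$ at a point of $A$ has $\Hau^s(\Sigma(E'))>0$.
\end{itemize}

Assume that $\Hau^s(\Sigma)>0$ for some $s>n-3$. By $(*)$, there are convex cones $K$ containing an entire minimizer with $\Hau^s(\Sigma)>0$. Choose one for which $V:=\lin K$ has maximal dimension. For $x\in\overline K\setminus V$ we have $\lin T_xK\supsetneq V$. So, by $(*)$, every entire minimizer in $K$ has $\Hau^s(\Sigma\setminus V)=0$.

The monotonicity formula holds about every point of $V$. Thus $(*)$ gives minimizing cones in $K$ with $\Hau^s(\Sigma)>0$. Choose one that is invariant along a subspace $V'\subset V$ of maximal dimension. Applying $(*)$ once more, $\Hau^s(\Sigma\setminus V')=0$, and hence $\dim V'\ge n-2$.

The pair is therefore the product of $\R^{n-2}$ with a minimizing cone in dimension three. By Theorem \ref{thm:cones} or Lemma \ref{lem:half}, it is horizontal. Its set $\Sigma$ is then empty, a contradiction.
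\end{proof}

\section{Construction of the examples}\label{sec:ex}

Part (i) of Theorem \ref{thm:ex} rests on the fact that an edge, however flat, determines the direction in which the contact line crosses it. A similar sensitivity is known for harmonic functions on singular spaces \cite{DPN}.

\begin{proof}[Proof (of Theorem \ref{thm:ex}(i)).]
We use containers close to $\{t>0\}$, with $L$ so small that $\gamma\sqrt{1+L^2}<1$.

Let $E$ be a minimizer in $B_R$, with $1<R'<R\le2$. Then $E$ is the only minimizer with datum $E$ outside $B_{R'}$. Indeed, any such minimizer $F$ also minimizes in $B_R$. A component of its interior interface contained in $\overline B_{R'}$ would enclose a bounded set $G\subset\Omega$. Since $\gamma P(G;\de\Omega)<P(G;\Omega)$, the set $F\Delta G$ would have less energy. So all components, for $F$ and for $E$, leave $\overline B_{R'}$, and $F=E$ by analytic continuation.

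By Lemma \ref{lem:cpt}, every sufficiently close convex subset of $\Omega$ thus contains a minimizer in $B_{R'}$ that is as close to $E$ as we wish. We use this repeatedly, with radii decreasing to $1$.

Start with a half-space and a planar minimizer through $p_0=0$. Suppose that $\Omega_k$ is smooth, and is flat near a contact point $p_k$ of the minimizer $E_k$. Choose a unit vector $e_k$ tangent to the wall and transversal to the contact line at $p_k$. Only one line is forbidden, so we can arrange that the directions of the $x'$-components of the $e_k$ are dense.

Intersect $\Omega_k$ with a slightly tilted half-space whose boundary contains $p_k+\R e_k$. For a small fixed $\delta$, the points $p_k\pm\delta e_k$ lie off the interface and in opposite phases, and this persists for the new minimizer. So the new interface meets the edge at a point $q_k$ between them. By Theorem \ref{thm:3d}, at some scale $r_k<2^{-k}$ about $q_k$ the new pair is $2^{-k}$-close to a planar cone in a wedge with edge direction $e_k$. We take the opening of this wedge within $2^{-k}$ of $\pi$. The normal of the planar cone lies in the bisector plane of the wedge.

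Now mollify the graph function very slightly. There are wet and dry points on a flat face arbitrarily close to $q_k$. So the next minimizer $E_{k+1}$ has a contact point $p_{k+1}$ on a flat part of the wall, with $|p_{k+1}-q_k|<2^{-k}r_k$.

Take the later perturbations so small that $(\Omega_k,E_k,p_k)$ converges to some $(\Omega,E,p)$, with $p\in B_1$ and the following properties for each $k$:
\begin{itemize}
\item $|p-q_k|\le2^{1-k}r_k$;
\item $(\Omega_{q_k,r_k},E_{q_k,r_k})$ is $2^{1-k}$-close to the $k$-th planar cone;
\item two normals of $\Omega$ at the same point of $B_k$ differ by at most $2^{-k}$.
\end{itemize}
Then $\Omega$ is convex and $C^1$, and $E$ minimizes in $B_1$. If $e_k\to e$ along a subsequence, the blow-ups at $p$ along the corresponding $r_k$ have contact line orthogonal to $e$. Every direction $e$ of the tangent plane occurs.
\end{proof}

For the remaining parts we use sub-calibrations, as in \cite{DPP}, with a condition on the wall as in \cite{V}. Let $Z$ be smooth and $0$-homogeneous on $\overline K\setminus\{0\}$, with $|Z|\le1$ and $Z=\nu_E$ on the interface of $E$. Suppose that $\Div Z$ (in $K$) and $Z\cdot\eta-\gamma$ (on $\de K$) are nonnegative on $E$ and nonpositive on its complement. For $E\Delta F\Subset B_R$, the divergence theorem gives
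\begin{equation}\label{eq:cal}
\F(F;B_R)-\F(E;B_R)\ge\int_K(\chi_E-\chi_F)\Div Z+\int_{\de K}(\chi_E-\chi_F)(Z\cdot\eta-\gamma)\ge0 .
\end{equation}

\begin{proof}[Proof (of Theorem \ref{thm:ex}(ii)).]
In $\R^4$ let $u:=x_1(|x|+\delta t)^{1/2}$ and $Z:=\nabla u/|\nabla u|$. For $\delta=0$ and $s:=x_1/|x|$, a computation gives
\[
|x|\Div Z=s\,\big(\tfrac14+\tfrac{25}8s^2\big)\big(1+\tfrac54s^2\big)^{-3/2}.
\]
For $\delta>0$ we have $\de_tu/x_1>0$ on $\{t=0\}$. Let $\Omega_\lambda:=\{t>\lambda|x'|\}$, and fix $\delta$ and then $\lambda$ small and positive. By symmetry, $\Div Z$ and $Z\cdot\eta$ vanish on $\{x_1=0\}$. By continuity, the smooth functions
\begin{equation}\label{eq:strict}
x_1^{-1}\Div Z\ \text{ on }\overline{\Omega_\lambda}\cap\de B_1,\qquad x_1^{-1}Z\cdot\eta\ \text{ on }\de\Omega_\lambda\cap\de B_1
\end{equation}
are strictly positive.

In the great sphere $\{x_1=0\}\cap\de B_1$, take a cap slightly larger than $\{t\ge0\}$. The Jacobi operator $\Delta+2$ with Dirichlet condition is invertible on it. The implicit function theorem therefore gives minimal graphs $\Gamma\subset\de B_1$ over the cap, arbitrarily small in $C^5$, whose boundaries lie in no great sphere. By analyticity, no open piece of $\Gamma$ lies in a great sphere.

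Fermi coordinates and a cutoff give a $1$-homogeneous diffeomorphism $\Psi$, defined near $\overline{\Omega_\lambda}\setminus\{0\}$ and $C^4$-close to the identity on $\de B_1$. It maps $\{x_1=0\}$ to the cone over $\Gamma$, and maps $e_1$ to the unit normal of that cone. The cone $K:=\Psi(\Omega_\lambda)$ is convex, because the link of $\Omega_\lambda$ is uniformly convex.

In the pull-back metric, $\{x_1=0\}$ is minimal and orthogonal to $\de\Omega_\lambda$. So $\Div Z$ and $Z\cdot\eta$, computed in this metric, still vanish on $\{x_1=0\}$. They are $C^1$-close to the original functions, and hence the quotients in \eqref{eq:strict} remain positive. By \eqref{eq:cal}, $\Psi(\Omega_\lambda\cap\{x_1>0\})$ is a minimizer in $K$. By slicing, its product with $\R^{n-3}$ is a minimizer, and it has $\Sigma=\{0\}\times\R^{n-3}$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:ex}(iii)).]
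Let $\gamma>0$. Choose linearly independent unit vectors $\nu,\eta_1,\eta_2$ with $\nu\cdot\eta_1=\nu\cdot\eta_2=\gamma$. Let $\eta_3$ be the unit vector in the direction of $\eta_1+\eta_2-\tau\nu$. Since $|\eta_1+\eta_2|<2$, we have $\nu\cdot\eta_3>\gamma$ for small $\tau>0$. The third face of $K:=\bigcap_i\{\eta_i\cdot x>0\}$ lies in $\{\nu\cdot x\ge0\}$. So \eqref{eq:cal}, with $Z\equiv\nu$, shows that $K\cap\{\nu\cdot x>0\}$ is a minimizer. Its interface is a sector with apex at the vertex.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CSZ} H.-D. Cao, Y. Shen, S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. 4 (1997), 637--644.
\bibitem{CEL} O. Chodosh, N. Edelen, C. Li, \emph{Improved regularity for minimizing capillary hypersurfaces}, Ars Inven. Anal. (2025), Paper No. 2.
\bibitem{CF} P. Concus, R. Finn, \emph{On the behavior of a capillary surface in a wedge}, Proc. Natl. Acad. Sci. USA 63 (1969), 292--299.
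\bibitem{DPM} G. De Philippis, F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. 216 (2015), 473--568.
\bibitem{DPN} G. De Philippis, J. N\'u\~nez-Zimbr\'on, \emph{The behavior of harmonic functions at singular points of RCD spaces}, Manuscripta Math. 171 (2023), 155--168.
\bibitem{DPP} G. De Philippis, E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009), 233--241.
\bibitem{EL} N. Edelen, C. Li, \emph{Regularity of free boundary minimal surfaces in locally polyhedral domains}, Comm. Pure Appl. Math. 75 (2022), 970--1031.
\bibitem{Emm} M. Emmer, \emph{Esistenza, unicit\`a e regolarit\`a nelle superfici di equilibrio nei capillari}, Ann. Univ. Ferrara 18 (1973), 79--94.
\bibitem{Giu} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.
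\bibitem{Gr} M. Gr\"uter, \emph{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. 58 (1987), 295--343.
\bibitem{GJ} M. Gr\"uter, J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986), 129--169.
\bibitem{HSi} R. Hardt, L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.
\bibitem{HSa} S. Hildebrandt, F. Sauvigny, \emph{Minimal surfaces in a wedge IV}, Calc. Var. Partial Differential Equations 8 (1999), 71--90.
\bibitem{Ket} C. Ketterer, \emph{Obata's rigidity theorem for metric measure spaces}, Anal. Geom. Metr. Spaces 3 (2015), 278--295.
\bibitem{LV1} G. P. Leonardi, G. Vianello, \emph{A vertex-skipping property for almost-minimizers of the relative perimeter in convex sets}, arXiv:2401.14725.
\bibitem{LV2} G. P. Leonardi, G. Vianello, \emph{Free-boundary monotonicity for almost-minimizers of the relative perimeter}, arXiv:2407.05039.
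\bibitem{LV3} G. P. Leonardi, G. Vianello, \emph{Stability of axial free-boundary hyperplanes in circular cones}, arXiv:2502.21205.
\bibitem{Li} C. Li, \emph{A polyhedron comparison theorem for 3-manifolds with positive scalar curvature}, Invent. Math. 219 (2020), 1--37.
\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MS} A. Mondino, D. Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.
\bibitem{Rei} E. R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.
\bibitem{RS} A. Ros, R. Souam, \emph{On stability of capillary surfaces in a ball}, Pacific J. Math. 178 (1997), 345--361.
\bibitem{Sim} L. Simon, \emph{Regularity of capillary surfaces over domains with corners}, Pacific J. Math. 88 (1980), 363--377.
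\bibitem{Tay} J. E. Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations 2 (1977), 323--357.
\bibitem{V} G. Vianello, \emph{Minimality of free-boundary axial hyperplanes in high dimensional circular cones via calibration}, arXiv:2601.06601.
\bibitem{WZ} G. Wang, X. Zhang, \emph{Regularity of stable capillary minimal hypersurfaces}, arXiv:2605.20964.
\end{thebibliography}

\end{document}
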